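\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\renewcommand{\phi}{\varphi}
\newcommand{\inj}{\hookrightarrow}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\et}{{\operatorname{\acute{e}t}}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\Puis}[1]{\{\!\{#1\}\!\}}

\numberwithin{equation}{section}

\newcounter{spec}
\newenvironment{thlist}{\begin{list}{\rm{(\roman{spec})}}%
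{\usecounter{spec}\labelwidth=20pt\itemindent=0pt\labelsep=10pt}}%
{\end{list}}

\newtheorem{Th}{Theorem}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title{Brauer classes which do not lift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Brauer group of a discrete valuation ring containing $\Q$ need not surject onto that of its residue field. The same is true of $H^n(-,\Q/\Z(n-1))$ in every degree $n\ge 1$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a local ring with residue field $F$. Is the map $\Br(R)\to \Br(F)$ surjective? This question goes back, as far as we know, to Auslander and Goldman \cite{ag}, and is one of the lifting problems studied by Saltman \cite{sal1,sal2}. If $R$ contains a field with enough roots of unity, the answer is yes: by the Merkurjev-Suslin theorem \cite{ms}, $\Br(F)$ is generated by symbol algebras, and these obviously lift.

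The strongest positive result is due to Merkurjev \cite{merk}. For an odd prime $p$ different from the characteristic, he proved that the $p$-primary part of $\Br(F)$ is generated by corestrictions of cyclic algebras, and that it lifts to any local algebra with residue field $F$. For $p=2$, his generation theorem requires a square root of $-1$ (see \cite[\S 3]{abgv}). Kahn \cite{kahn} extended these results to higher degrees, assuming what is now the norm residue isomorphism theorem; here again there is a restriction at $2$, which excludes the fields $k$ such that $\Gal(k(\mu_{2^\infty})/k)$ has torsion. The first such field is $\Q$. We show that, over $\Q$, both the lifting and the generation statements are false.

\begin{Th}\label{T1} There is a discrete valuation ring $R$, essentially of finite type over $\Q$, with residue field $F$, and a class in $\Br(F)$, killed by $16$, which is not in the image of $\Br(R)$. This class is not a sum of corestrictions of cyclic algebras from finite extensions of $F$.
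\end{Th}

This is the case $n=2$, $k=\Q$ of the following theorem.

\begin{Th}\label{T2} Let $n\ge 1$, and let $k$ be a subfield of $\Q_2^t$. There is a $k$-torus $T$, with function field $F$, and a class $\alpha\in \sH^n(F)$, killed by $2^{n+2}$, with the following properties:
\begin{thlist}
\item If $U$ is an open subset of an affine space over $k$, then $\alpha$ is not the value of an element of $\sH^n(U)$ at an $F$-point of $U$.
\item There is a discrete valuation ring $R$, essentially of finite type over $k$ and with residue field $F$, such that $\alpha$ is not in the image of $\sH^n(R)$.
\item $\alpha$ is not a sum of elements $\Cor_{L/F}(\gamma\cup (a))$ with $L/F$ finite, $\gamma\in \sH^{n-1}(L)$ and $a\in L^*$.
\end{thlist}
\end{Th}

In this statement, $\sH^n(X)$ stands for $H^n_\et(X,\Q/\Z(n-1))$, so that $\sH^2$ of a local ring is its Brauer group, and $\Q_2^t$ is the maximal tamely ramified extension of $\Q_2$. Thus $k$ may be $\Q$, $\Q_2$, or any number field of odd degree. By (iii), Galois cohomology with these coefficients needs new generators in every degree as a module over Milnor $K$-theory, even if corestrictions are allowed.

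The closest earlier negative result is Saltman's observation \cite{sal1} that, because of Wang's counterexample to Grunwald's theorem \cite{wang}, cyclic extensions of degree $8$ need not lift. This concerns lifts of the same order, while those of Theorem \ref{T2} may have any order.

We prove that $\alpha$ cannot be joined to a constant class by a rational curve. For this we specialise twice: first from characteristic $0$ to characteristic $2$, then along a valuation for which the Galois action degenerates into a vector field $\partial$. The class becomes a logarithmic $n$-form, which we evaluate on the vector fields $\partial,\partial^2,\dots,\partial^{2^{n-1}}$. The main point is that, along a rational curve, the resulting function has no poles (Lemma \ref{l6.2}). Specialising $R$-equivalence is a familiar idea \cite{kol2}, and so is the use of differential forms in characteristic $p$ as an obstruction to rational curves \cite{kol1,totaro}. The local computation in Lemma \ref{l6.2} is of the kind made by Kato in his theory of Swan conductors \cite{kato}.

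\section{Construction of $T$ and $\alpha$}\label{s1}

We fix $n\ge 1$ and put $q=2^n$, $m=2^{n+2}$. Let
\[G=(\Z/m)^*=\Gal(\Q(\mu_m)/\Q).\]
It is the product of the cyclic groups generated by $\sigma=5$ and $\tau=-1$, of orders $q$ and $2$. We have $1-5^q=me$ with $e$ odd. We also fix a generator $\zeta=(\zeta_{2^j})$ of $\Z_2(1)$.

Let $\Lambda$ be the free $\Z[\langle\sigma\rangle]$-module with basis $X_1,\dots,X_n,Y_1,\dots,Y_n$. We make it a $G$-module by
\[\tau X_i=X_i,\qquad \tau Y_i=(\sigma-1)X_i-Y_i.\]
Let $T$ be the torus over $\Q$ with character group $\Lambda$, and let $F=k(T)$. Consider the following elements of $\Lambda^{\otimes n}$:
\begin{align*}
u&=X_1\otimes\dots\otimes X_n,\\
g&=\sum_{i=1}^n X_1\otimes\dots\otimes X_{i-1}\otimes Y_i\otimes \sigma X_{i+1}\otimes\dots\otimes \sigma X_n,\\
h&=\sum_{j=0}^{q-1}5^{q-1-j}\sigma^j(g-2u).
\end{align*}

\begin{lemma}\label{l1.1} We have $(\sigma-5)h=me(g-2u)$ and $(1+\tau)h=meu$.
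\end{lemma}

\begin{proof} The sum $(1+\tau)g$ telescopes to $(\sigma-1)u$, hence $(1+\tau)(g-2u)=(\sigma-5)u$. Both formulas now follow from
\[(\sigma-5)\sum_{j=0}^{q-1} 5^{q-1-j}\sigma^j=1-5^q.\qedhere\]
\end{proof}

By this lemma, $\zeta_m\mapsto h$ defines a homomorphism of Galois modules $\mu_m\to \Lambda^{\otimes n}/m$. Let $c\in H^1(F,\Hom(\Lambda,\mu_m))$ be the image of the generic point of $T$ by the boundary map for multiplication by $m$ on $T$. We define $\alpha$ as the image of the $n$-th cup power of $c$ under
\begin{multline*}
H^n(F,\Hom(\Lambda^{\otimes n},\mu_m^{\otimes n}))\to H^n(F,\Hom(\mu_m,\mu_m^{\otimes n}))\\
=H^n(F,\mu_m^{\otimes (n-1)})\to \sH^n(F).
\end{multline*}

\section{Reduction to $R$-equivalence}\label{s2}

Let $\sO$ be the semi-local ring of $\P^1_F$ at the points $t=0$ and $t=\infty$. We say that an element of $\sH^n(F)$ is \emph{$R$-trivial} if it is of the form $\beta(0)-\beta(\infty)$ for some $\beta\in \sH^n(\sO)$. Such elements form a subgroup. From \S \ref{s3} on, our aim will be to prove:

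\begin{prop}\label{p2.1} For any $\alpha_0\in \sH^n(k)$, the class $\alpha-\alpha_0$ is not $R$-trivial.
\end{prop}

\begin{proof}[Proof that Proposition \ref{p2.1} implies Theorem \ref{T2}] Suppose that $\alpha=\beta(p_0)$ with $\beta\in\sH^n(U)$ and $p_0\in U(F)$, where $U$ is as in (i). Since $k$ is infinite, there is a point $p_\infty\in U(k)$. The formula $(p_0+tp_\infty)/(1+t)$ defines a morphism $\Spec \sO\to U$. Pulling back $\beta$, we see that $\alpha-\beta(p_\infty)$ is $R$-trivial, a contradiction. This proves (i).

The torus $T_k$ is birational to a hypersurface in some $\A^N_k$. Let $R$ be the local ring of $\A^N_k$ at the generic point of this hypersurface. Any element of $\sH^n(R)$ comes from an open neighbourhood of that point, so (ii) follows from (i).

Finally, $\Cor_{L/F}(\gamma\cup(a))$ is $R$-trivial: take
\[\beta=\Cor_{\sO\otimes_FL/\sO}\left(\gamma\cup\left(\frac{t+a}{t+1}\right)\right).\]
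This gives (iii).
\end{proof}

\section{Elementary lemmas on specialisation}\label{s3}

We write $K_n(L)$ for the $n$-th Milnor $K$-group of a field $L$. Let $v$ be a valuation on $L$, with value group $\Z$ or $\Q$ and residue field $\bar L$, and let $r\mapsto \pi^r$ be a homomorphic section of $v$. For $a\in L^*$, let $\bar a\in \bar L^*$ be the residue class of $a\pi^{-v(a)}$. As in \cite[\S 2]{milnor}, there is a homomorphism
\[\spe:K_n(L)\to K_n(\bar L),\qquad \{a_1,\dots,a_n\}\mapsto \{\bar a_1,\dots,\bar a_n\}.\]
Indeed, if $a\ne 0,1$, then either $\bar a=1$, or $\overline{1-a}$ is one of $1$, $-\bar a$, $1-\bar a$.

A first example is the field of Puiseux series $\ell\Puis{\pi}=\bigcup_N \ell((\pi^{1/N}))$ over a field $\ell$. A second one is $L(t)$ with its valuations at $0$ and $\infty$, and $\pi=t$, $\pi=t^{-1}$ respectively. This gives two maps $s_0,s_\infty:K_n(L(t))\to K_n(L)$, and we set
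\[\delta=s_0-s_\infty.\]
Automorphisms of $L$ will always be extended to $L(t)$ by fixing $t$; they commute with $\delta$.

Suppose that $v$ has value group $\Q$. For $r\in\Q$, we have the Gauss valuation $v_r(\sum a_jt^j)=\min (v(a_j)+jr)$ on $L(t)$. We identify its residue field with $\bar L(t)$ by sending the class of $t\pi^{-r}$ to $t$, and get
\[\spe_r:K_n(L(t))\to K_n(\bar L(t)).\]

\begin{lemma}\label{l3.1} Let $w\in K_n(L(t))$. Then $\delta(\spe_r w)=0$ for all but finitely many $r\in\Q$, and
\[\spe(\delta w)=\sum_{r\in \Q}\delta(\spe_r w).\]
\end{lemma}

\begin{proof} We may assume that $w=\{f_1,\dots,f_n\}$ for nonzero polynomials $f_i=\sum_j a_{ij}t^j$. Let $S_i(r)$ be the set of indices $j$ at which $v(a_{ij})+jr$ is minimal. The $i$-th entry of $\spe_r w$ is $\sum_{j\in S_i(r)}\bar a_{ij}t^j$. For $r$ outside a finite set, each $S_i(r)$ has a single element $j_i(r)$; put then
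\[y(r)=\{\bar a_{1,j_1(r)},\dots,\bar a_{n,j_n(r)}\}.\]
For any $r$ and small $\varepsilon>0$, we have $\min S_i(r)=j_i(r+\varepsilon)$ and $\max S_i(r)=j_i(r-\varepsilon)$. Hence $\delta(\spe_r w)=y(r+\varepsilon)-y(r-\varepsilon)$. The step function $y$ has finitely many jumps, all at rational numbers; it equals $\spe(s_0w)$ for $r\gg 0$ and $\spe(s_\infty w)$ for $r\ll 0$. So the sum telescopes as stated.
\end{proof}

\begin{lemma}\label{l3.2} Let $\rho$ be an automorphism of $L$ which preserves $v$, and such that $\rho(\pi^r)/\pi^r$ has residue class $1$ for all $r$. Then $\spe$ and all the $\spe_r$ commute with $\rho$.
\end{lemma}

\begin{proof} We have $\overline{\rho(a)}=\rho(\bar a)$ for $a\in L^*$, and $\rho$ does not change the sets $S_i(r)$ of the previous proof.
\end{proof}

\section{Reformulation in characteristic $2$}\label{s4}

If $L$ is a field with two automorphisms called $\sigma$ and $\tau$, we set
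\[Q(L)=\{b\in K_n(L)\otimes \Q_2/\Z_2\mid \sigma b=5b,\ \tau b=-b\}.\]
Let $\bar E$ be the field of fractions of the group algebra $\bar\F_2[\Lambda]$, on which $G$ acts through $\Lambda$. Whenever $\Lambda$ is contained in the multiplicative group of a field $L$, we write $\{y\}$ for the image in $K_n(L)$ of an element $y\in\Lambda^{\otimes n}$.

\begin{prop}\label{p4.1} Suppose that $\alpha-\alpha_0$ is $R$-trivial for some $\alpha_0\in\sH^n(k)$. Then $\{h\}\otimes 1/m\in \delta Q(\bar E(t))$.
\end{prop}

\begin{proof} Let $E=\bar\Q_2(T)$, the field of fractions of $\bar\Q_2[\Lambda]$. Since $\Q_2(\mu_{2^\infty})/\Q_2$ is totally and wildly ramified, we can choose elements of $\Gal(\bar \Q_2/\Q_2^t)$ whose $2$-adic cyclotomic characters are $5$ and $-1$. We call them again $\sigma$ and $\tau$. They act on $E$ by $F$-automorphisms, extending the given action on $\Lambda$.

For any field $L\supset\bar \Q_2$, the norm residue map
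\[K_n(L)\otimes\Q_2/\Z_2\to H^n(L,\Q_2/\Z_2(n))=H^n(L,\Q_2/\Z_2(n-1))\otimes\Z_2(1)\]
is bijective (\cite{ms} for $n=2$, \cite{voe} in general). For $\gamma\in \sH^n(L)$, let $b(\gamma)$ be the element of the left hand side corresponding to $\gamma_2\otimes\zeta$, where $\gamma_2$ is the $2$-primary component of $\gamma$. As $\sigma$ and $\tau$ act on $\Z_2(1)$ by $5$ and $-1$, extending scalars and applying $b$ gives homomorphisms
\[b:\sH^n(F)\to Q(E),\qquad b:\sH^n(\sO)\to Q(E(t)).\]
By construction, $b(\alpha)=\{h\}\otimes 1/m$. Also $b(\alpha_0)=0$, since $E$ contains an algebraic closure of $k$.

Let $\beta\in \sH^n(\sO)$. Then $\beta$ and $\beta(0)$ have the same image in $\sH^n(E[[t]])$, because $E[[t]]$ is henselian. Hence $b(\beta)$ and $b(\beta(0))$ have the same image in $K_n(E((t)))\otimes\Q_2/\Z_2$. Applying $\spe$ for the $t$-adic valuation, we get $s_0b(\beta)=b(\beta(0))$. Similarly $s_\infty b(\beta)=b(\beta(\infty))$. The hypothesis therefore gives
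\begin{equation}\label{eq4.1}
\{h\}\otimes 1/m=\delta b_1\quad\text{for some } b_1\in Q(E(t)).
\end{equation}

Give $E$ the valuation $v(\sum a_\lambda\lambda)=\min v_2(a_\lambda)$, where $a_\lambda\in\bar\Q_2$ and $\lambda\in\Lambda$. It has value group $\Q$ and residue field $\bar E$. For the section we take a compatible system of rational powers of $2$. Since $\sigma$ and $\tau$ belong to the wild inertia group, they satisfy the hypothesis of Lemma \ref{l3.2} and act trivially on $\bar\F_2$. Thus $\spe_r b_1\in Q(\bar E(t))$ for all $r$. We conclude by applying $\spe$ to \eqref{eq4.1} and using Lemma \ref{l3.1}.
\end{proof}

\section{Degenerating $\sigma$ into a vector field}\label{s5}

Let $\kappa$ be a separable closure of the rational function field $\bar\F_2(x_0,\dots,x_{q-1},z)$; we agree that $x_j=0$ for $j<0$. In this section and the next, $\ell$ denotes either $\kappa$ or $\kappa(t)$. Let $\partial$ be the derivation of $\ell$ such that
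\[\partial x_j=x_{j-1},\qquad \partial z=\partial t=0.\]

The field $\ell$ is formally \'etale over the polynomial ring in its variables. Hence there is a unique automorphism $\sigma$ of the $\bar\F_2[[\pi]]$-algebra $\ell[[\pi]]$ which is the identity modulo $\pi$, fixes $z$ and $t$, and satisfies $\sigma x_j=x_j+\pi x_{j-1}$. By uniqueness, $\sigma^q=1$ and
\begin{equation}\label{eq5.1}
\sigma f\equiv f+\pi\,\partial f\pmod{\pi^2}\qquad (f\in \ell).
\end{equation}
We extend $\sigma$ to $P_\ell=\ell\Puis{\pi}$ by fixing all the $\pi^r$. Put
\[P'_\ell=P_\ell(\theta),\qquad \theta^2+\theta=z/\pi.\]
This is a quadratic field extension, because $z$ is not a square in $\ell$. We let $G$ act on $P'_\ell$ by requiring that $\sigma\theta=\theta$ and that $\tau$ generate $\Gal(P'_\ell/P_\ell)$. This action is faithful. For $\ell=\kappa$ we simply write $P$ and $P'$.

\begin{lemma}\label{l5.1} There is a $G$-equivariant embedding $\phi:\bar E\inj P'$ such that
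\[\phi(X_i)\in x_{2^{i-1}}+\pi\kappa[[\pi]]\qquad (1\le i\le n).\]
\end{lemma}

\begin{proof} Let $B=\kappa((\pi))(\theta)$, a complete $G$-stable subfield of $P'$. Let $x=x_{2^{i-1}}$. As $\kappa$ is separably closed, there is $\lambda_i\in\kappa$ such that $\lambda_i+z\lambda_i^2=\partial x/x$. Then
\[(1+\pi\lambda_i\theta)\cdot\tau(1+\pi\lambda_i\theta)=1+\pi(\lambda_i+z\lambda_i^2)=\sigma x/x.\]
Hence $X_i\mapsto x_{2^{i-1}}$, $Y_i\mapsto 1+\pi\lambda_i\theta$ defines an element $\phi_0\in\Hom_G(\Lambda,B^*)$.

It remains to make $\phi_0$ generic. We have $\Hom_G(\Lambda,B^*)=S(B^G)$, where $S$ is the torus with character group $\Lambda$ over the complete field $B^G$. A nonzero element of $\bar\F_2[\Lambda]$ is a nonzero regular function on $S_B$. Since $S$ is smooth and geometrically irreducible, its zero set in $S(B^G)$ is closed with empty interior, by the implicit function theorem. As $\bar\F_2[\Lambda]$ is countable, Baire's theorem provides points $\phi\in S(B^G)$, arbitrarily close to $\phi_0$, which lie in none of these zero sets. Such a $\phi$ induces an equivariant embedding of $\bar E$ into $B$. Finally, $\phi(X_i)$ is fixed by $\tau$, hence lies in $\kappa((\pi))$, and it has the required form if $\phi$ is close enough to $\phi_0$.
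\end{proof}

Since we are in characteristic $2$, the operators $\partial_i=\partial^{2^{i-1}}$ ($1\le i\le n$) are derivations of $\ell$. Define homomorphisms
\begin{gather*}
I:K_n(\ell)\to \ell,\qquad I(y)=(\dlog y)(\partial_1,\dots,\partial_n),\\
J=I\circ\spe:K_n(P)\to \kappa,
\end{gather*}
where $\dlog\{f_1,\dots,f_n\}=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n}$. Thus $I\{f_1,\dots,f_n\}=\det(\partial_if_j/f_j)$. As $\partial_iz=0$, we also have
\begin{equation}\label{eq5.2}
I(y)=(dz\wedge \dlog y)(\partial/\partial z,\partial_1,\dots,\partial_n).
\end{equation}

We identify $\bar E$ with a subfield of $P'$ by Lemma \ref{l5.1}. The $X_i$ then lie in $P$, and we regard $\{u\}=\{X_1,\dots,X_n\}$ as an element of $K_n(P)$.

\begin{lemma}\label{l5.2} $J\{u\}\ne 0$.
\end{lemma}

\begin{proof} We have $\spe\{u\}=\{x_1,x_2,x_4,\dots,x_{2^{n-1}}\}$. The matrix with entries $\partial_i x_{2^{j-1}}=x_{2^{j-1}-2^{i-1}}$ is triangular, with $x_0$ on the diagonal.
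\end{proof}

\section{Two vanishing properties of $J$}\label{s6}

We write $C$ for the Cartier operator on closed forms over a field of characteristic $2$. It kills exact forms, fixes the image of $\dlog$, and satisfies $C(f^2\eta)=fC\eta$.

The variables of $\ell$ form a finite $2$-basis of $\ell$, which is also a $2$-basis of $P_\ell$ since $P_\ell^2=\ell^2\Puis{\pi}$. Hence any $\omega\in\Omega^n_{P_\ell}$ has a unique expansion $\omega=\sum \omega_r\pi^r$ with $\omega_r\in \Omega^n_\ell$. We have $d\omega=\sum (d\omega_r)\pi^r$ and, if $\omega$ is closed,
\begin{equation}\label{eq6.1}
C\omega=\sum (C\omega_r)\pi^{r/2}.
\end{equation}
If $\omega=\dlog w$ with $w\in K_n(P_\ell)$, then $\omega_r=0$ for $r<0$ and $\omega_0=\dlog(\spe w)$. In this case, \eqref{eq5.1} gives
\begin{equation}\label{eq6.2}
(\sigma-1)\omega=\pi\, \mathcal{L}\omega_0+\text{terms of higher order,}
\end{equation}
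where $\mathcal{L}=d\iota+\iota d$ is the Lie derivative along $\partial$, and $\iota$ is the contraction with $\partial$.

We have $\Omega^n_{P'_\ell}=P'_\ell\otimes_{P_\ell}\Omega^n_{P_\ell}$, so $\Omega^n_{P_\ell}$ is the group of $\tau$-invariant forms over $P'_\ell$. Let us call \emph{norm} a form $(1+\tau)\dlog w'$ with $w'\in K_n(P'_\ell)$.

\begin{lemma}\label{l6.1} If $\xi$ is a norm, there is a closed form $\eta\in\Omega^n_{P_\ell}$ such that $z\pi^{-1}\xi=C\eta-\eta$.
\end{lemma}

\begin{proof} Write $\xi=(1+\tau)\omega'$ with $\omega'=\dlog w'$, and let $\eta=\omega'+\theta^2\xi$. This form is closed, and it is $\tau$-invariant since $\tau\theta=\theta+1$. We have $C\eta=\omega'+\theta\xi$, hence $C\eta-\eta=(\theta^2+\theta)\xi$.
\end{proof}

\begin{prop}\label{p6.1} Let $w\in K_n(P)$. If $\dlog w$ is a norm, then $J(w)=0$.
\end{prop}

\begin{proof} Apply Lemma \ref{l6.1} to $\xi=\dlog w$. If the lowest exponent of $\pi$ in $\eta$ is negative, it is also the lowest exponent in $C\eta-\eta$, by \eqref{eq6.1}. Hence $\eta_r=0$ for $r<-1$. Comparing the coefficients of $\pi^{-1}$, we find $z\xi_0=\eta_{-1}$. Since $\xi_0$ and $\eta_{-1}$ are closed, this implies $dz\wedge\xi_0=0$. We conclude by \eqref{eq5.2}.
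\end{proof}

\begin{lemma}\label{l6.2} Let $y\in K_n(\kappa(t))$ and $\gamma=\dlog y$. Suppose that $z\mathcal{L}\gamma=C\eta-\eta$ for some closed form $\eta\in \Omega^n_{\kappa(t)}$. Then $I(y)\in\kappa$ and $I(\delta y)=0$.
\end{lemma}

\begin{proof} For $f\in \kappa(t)^*$, the function $\partial_if/f$ is regular at $t=0$ with value $\partial_ia/a$, where $a$ is the first nonzero coefficient in the Laurent expansion of $f$. The same holds at $\infty$. Hence $I(y)$ is regular at $0$ and $\infty$, with values $I(s_0y)$ and $I(s_\infty y)$. It is therefore enough to show that $I(y)$ belongs to the local ring $A=\kappa[t]_{(f)}$ for every monic irreducible polynomial $f$.

The derivations $\partial_i$ and $\partial/\partial z$ preserve $A$. We may write
\[\gamma=\frac{df}{f}\wedge\rho+\gamma',\qquad \rho\in\Omega^{n-1}_A,\quad \gamma'\in\Omega^n_A.\]
If $\partial f=0$, then $\partial_if=0$ for all $i$ and $I(y)=\gamma'(\partial_1,\dots,\partial_n)\in A$. Suppose that $\partial f\ne 0$. Since $f$ is monic, $\deg\partial f<\deg f$, so $\partial f$ is a unit of $A$. By \eqref{eq5.2}, it suffices to prove that
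\begin{equation}\label{eq6.3}
\frac{df}{f}\wedge dz\wedge\rho\in\Omega^{n+1}_A.
\end{equation}

Let $W=\Omega^n_A+\frac{df}{f}\wedge\Omega_A^{n-1}$. For $\omega\in \Omega^n_{\kappa(t)}$, let $\ord\omega$ be the supremum of the integers $j$ such that $\omega\in f^jW$. We claim that
\begin{equation}\label{eq6.4}
\ord C\omega\ge \tfrac12\ord\omega\quad\text{if $\omega$ is closed.}
\end{equation}
Indeed, $A/f$ is a finite extension of $\kappa$, hence has a $2$-basis with $q+1$ elements. Lift it to units $f_1,\dots,f_{q+1}$ of $A$, and put $f_0=f$. For $\nu\in\{0,1\}^{q+2}$, write $f^\nu=\prod f_i^{\nu_i}$. If $v$ is the valuation of $A$, then
\[v\Big(\sum_\nu a_\nu^2f^\nu\Big)=\min_\nu\,(2v(a_\nu)+\nu_0)\qquad (a_\nu\in\kappa(t)).\]
As $[\kappa(t):\kappa(t)^2]=2^{q+2}$, it follows that the $f^\nu$ form a basis of $A$ over $A^2$. So the $n$-fold exterior products $\omega_M$ of the $df_i/f_i$ form a basis of the $A$-module $W$. If $\omega=\sum_{\nu,M} a_{\nu,M}^2f^\nu\omega_M$ is closed, then $C\omega=\sum_M a_{0,M}\omega_M$, and \eqref{eq6.4} follows.

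Since $\gamma$ is closed, $z\mathcal{L}\gamma=dz\wedge\iota\gamma+d(z\,\iota\gamma)$. After adding the exact form $d(z\,\iota\gamma)$ to $\eta$, we may thus assume that $C\eta-\eta=dz\wedge\iota\gamma$. Computing $\iota\gamma$, we get
\[C\eta-\eta\equiv f^{-1}\psi\pmod W,\qquad \psi=(\partial f)\,dz\wedge\rho\in\Omega^n_A.\]
If we had $\ord\eta\le -2$, then \eqref{eq6.4} would give $\ord(C\eta-\eta)=\ord\eta\le -2$, which is false. So $\ord\eta\ge -1$, and $C\eta\in W$ by \eqref{eq6.4} again. Therefore
\[f\eta\in\psi+fW\subset \Omega^n_A.\]
As $\eta$ is closed, $\frac{df}{f}\wedge f\eta=d(f\eta)$ lies in $\Omega^{n+1}_A$. So does $\frac{df}{f}\wedge fW=df\wedge \Omega^n_A$. Hence $\frac{df}{f}\wedge\psi\in\Omega^{n+1}_A$, which is \eqref{eq6.3} because $\partial f$ is a unit.
\end{proof}

\begin{prop}\label{p6.2} Let $w\in K_n(P(t))$. Suppose that
\[(\sigma-1)\dlog w=(1+\tau)\dlog w'\]
for some $w'\in K_n(P'(t))$. Then $J(\delta w)=0$.
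\end{prop}

\begin{proof} Let $r\in\Q$. Sending $t$ to $\pi^rt$ defines a $G$-equivariant embedding $P'(t)\inj P'_{\kappa(t)}$. It maps $P(t)$ into $P_{\kappa(t)}$, and transforms $\spe_r$ into $\spe$. Let $\omega\in \Omega^n_{P_{\kappa(t)}}$ be the image of $\dlog w$, so that $\omega_0=\dlog(\spe_rw)$. By hypothesis, $(\sigma-1)\omega$ is a norm, so Lemma \ref{l6.1} gives a closed form $\eta$ with $z\pi^{-1}(\sigma-1)\omega=C\eta-\eta$. By \eqref{eq6.1} and \eqref{eq6.2}, the constant terms of this equation read
\[z\mathcal{L}\omega_0=C\eta_0-\eta_0.\]
Hence $I(\delta(\spe_r w))=0$ by Lemma \ref{l6.2}. Summing over $r$ and using Lemma \ref{l3.1}, we get $J(\delta w)=0$.
\end{proof}

\section{End of proof of Proposition \ref{p2.1}}\label{s7}

We need two results on a field $L$ of characteristic $2$.

\begin{thm}\label{t7.1} a) {\rm (Bloch-Gabber-Kato \cite[Th. 2.1]{bk})} The map $\dlog$ induces an isomorphism of $K_n(L)/2$ onto the group of closed $n$-forms fixed by $C$.\\
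b) {\rm (Suslin \cite{suslin} for $n=2$, Izhboldin \cite{izh})} $K_n(L)$ has no $2$-torsion.
\end{thm}

\begin{proof}[Proof of Proposition \ref{p2.1}] Suppose that $\alpha-\alpha_0$ is $R$-trivial. By Proposition \ref{p4.1} and Lemma \ref{l5.1}, there is $b\in Q(P'(t))$ such that $\delta b=\{h\}\otimes 1/m$. By Theorem \ref{t7.1} b), the sequence
\[0\to K_n(L)\to K_n(L)[1/2]\to K_n(L)\otimes\Q_2/\Z_2\to 0\]
is exact for $L=P'$ and for $L=P'(t)$. Lift $b$ to $\tilde b\in K_n(P'(t))[1/2]$. Then
\[w_1=(1+\tau)\tilde b\quad\text{and}\quad w'=(\sigma-5)\tilde b\]
belong to $K_n(P'(t))$, and $w''=\delta\tilde b-\{h\}/m$ belongs to $K_n(P')$. Since $\sigma$ and $\tau$ commute on $P'$, and by Lemma \ref{l1.1}, we have
\begin{equation}\label{eq7.1}
(\sigma-5)w_1=(1+\tau)w',\qquad \delta w_1=e\{u\}+(1+\tau)w''.
\end{equation}

The form $\dlog w_1$ is $\tau$-invariant, hence is defined over $P(t)$; it is closed and fixed by $C$. Applying Theorem \ref{t7.1} a) to $P(t)$ and then to $P'(t)$, we find $w\in K_n(P(t))$ whose image in $K_n(P'(t))$ is congruent to $w_1$ modulo $2$. As $5$ and $e$ are odd, \eqref{eq7.1} gives
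\[(\sigma-1)\dlog w=(1+\tau)\dlog w',\qquad \dlog(\delta w-\{u\})=(1+\tau)\dlog w''.\]
The first equation implies $J(\delta w)=0$ by Proposition \ref{p6.2}, and the second implies $J(\delta w-\{u\})=0$ by Proposition \ref{p6.1}. Hence $J\{u\}=0$, contradicting Lemma \ref{l5.2}. This proves Proposition \ref{p2.1}, and with it Theorems \ref{T2} and \ref{T1}.
\end{proof}

\begin{rk} Let $s\ge 2$. The proof goes through if one replaces $5$ by $1+2^s$, $m$ by $2^{n+s}$, $G$ by the subgroup of $(\Z/m)^*$ generated by $1+2^s$ and $-1$, and $g-2u$ by $g-2^{s-1}u$. This gives Theorem \ref{T2} over $k=\Q(\zeta_{2^s}+\zeta_{2^s}^{-1})$, with a class killed by $2^{n+s}$.
\end{rk}

\begin{rk} The invariant $J$ needs $n$ independent vector fields $\partial^{2^{i-1}}$, hence an automorphism $\sigma$ of order at least $2^n$. This is the reason for the number $16$ in Theorem \ref{T1}. The method does not decide whether every Brauer class of order $8$ lifts.
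\end{rk}

\end{document}
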